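# The Marchenko–Pastur threshold for determinant maximization and optimal design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest $k\times k$ principal minor of a positive semidefinite matrix is NP-hard to approximate within $e^{(1-\varepsilon)k}$, for every $\varepsilon>0$. So the base $e$ in Nikolov's algorithm is optimal, as he conjectured in 2015. More generally, for every fixed rational ratio $k/d\ge1$ of budget to dimension, we determine the approximation thresholds of D-, A- and E-optimal design with repetitions. We also give an algorithm that reaches the same threshold for D-optimal design without repetitions.

## 1. Introduction

Given $v_1,\dots,v_n\in\mathbb Q^d$ and $k\ge d$, a *design* is a set $S$ of $k$ indices, or a multiset if repetitions are allowed. Put $X_S=\sum_{i\in S}v_iv_i^\top$. D-design maximizes $(\det X_S)^{1/d}$, A-design minimizes $\operatorname{tr}X_S^{-1}$, and E-design maximizes $\lambda_{\min}(X_S)$. When $k=d$, $\det X_S$ is a principal minor of the Gram matrix.

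### Previous results

Nikolov [13] approximates the largest $k\times k$ principal minor of a positive semidefinite matrix within $e^{k+o(k)}$. He also approximates the largest $k$-simplex in the convex hull of given points within $e^{k/2+o(k)}$. Hardness within $\alpha^k$, for some constant $\alpha>1$, is due to Koutis [7], Çivril and Magdon-Ismail [3], and Di Summa et al. [5]. Nikolov conjectured that his bound is optimal. (He writes the factor as $e^{k-\varepsilon}$. His own algorithm achieves about $e^k/\sqrt{2\pi k}$, so we read it as $e^{(1-\varepsilon)k}$.) Recent work extends single-exponential approximation to all matroid constraints [2], but leaves the base open.

For designs with repetitions, the best known ratios are due to Singh and Xie [18], Nikolov, Singh and Tantipongpipat [15], and Lau, Wang and Zhou [8]. All three are proved in [8]. With $c=k/d$, they are:

| | Ratio achieved | Its upper bound, and limit as $d\to\infty$ |
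|---|---|---|
| D | $k\,((k-d)!/k!)^{1/d}$ | $\rho_D(c)=e\,(1-1/c)^{c-1}$ |
| A | $k/(k-d+1)$ | $\rho_A(c)=c/(c-1)$ |
| E | $(1-\sqrt{(d-1)/k})^{-2}$ | $\rho_E(c)=(1-c^{-1/2})^{-2}$ |

Here $\rho_D(1)=e$ and $\rho_A(1)=\rho_E(1)=\infty$. Integrality gaps are known [15, 16], as is hardness of D- and A-design within some constant at $k=d$ [5, 15]. To my knowledge, matching hardness was not known for any $c$. For D-design without repetitions, the best ratios I know are $e$ [18] and $k/(k-d-1)$ [9].

### New results

All reductions below are deterministic.

**Theorem 1.** For every $\varepsilon>0$, the following are NP-hard.

1. Approximating $\max_{|S|=d}\det X_S$ within $e^{(1-\varepsilon)d}$.
2. Approximating the volume of the largest simplex in the convex hull of given points of $\mathbb Q^d$ within $e^{(1-\varepsilon)d/2}$.
3. Approximating the maximum-entropy sampling value $\max_{|S|=s}\log\det J_{S,S}$, for a positive definite $n\times n$ matrix $J$, within additive error $(1-\varepsilon)\min\{s,n-s\}$. This holds both for $s\le n/2$ and for $s\ge n/2$.

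Part 3 matches the additive guarantee of Li, Fampa, Lee, Qiu, Xie and Yao [10], which is at most $\min\{s,n-s\}$.

**Theorem 2.** Fix a rational $c\ge1$. On instances with $k=cd$, with or without repetitions, it is NP-hard to approximate D-, A- or E-design within any constant smaller than $\rho_D(c)$, $\rho_A(c)$ or $\rho_E(c)$, respectively.

**Theorem 3.** Let $d<k\le n$, and let $C_0\succeq0$ be a rational matrix. A deterministic polynomial-time algorithm finds a set $S$ of $k$ distinct indices with
$$\det(C_0+X_S)\ \ge\ \frac{\rho_D(k/d)^{-d}}{11k}\ \max_{|T|=k}\det(C_0+X_T).$$

For fixed $c>1$, Theorem 3 gives ratio $\rho_D(c)+\varepsilon$ without repetitions, using enumeration when $d$ is bounded. For $c=1$, repetitions are useless and [13] applies. So $\rho_D(c)$ is the threshold in both models. For A- and E-design without repetitions we prove only the hardness side.

Theorems 1 and 2 follow from one gap theorem. For $t>0$, let $s_c(t)$ be the unique positive solution of
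$$ts+\frac{cs}{1+s}=1. \tag{1}$$
This is the Stieltjes transform at $-t$ of the Marchenko–Pastur law with mean $c$ and lower edge $(\sqrt c-1)^2$. Call $m\in\mathbb R^n_{\ge0}$ *admissible* if it has at most $k$ nonzero entries and their sum is at most $k$. Every design gives an admissible vector.

**Theorem 4.** Fix a rational $c\ge1$ and $\varepsilon\in(0,1)$. There is a rational $t_*>0$ for which the following is NP-hard. Given $v_1,\dots,v_n\in\mathbb Q^d$ of norm at most $1$, with $d\ge1/\varepsilon$ and $k=cd\le n/2$, distinguish two cases.

**Yes.** Some set $S$ of $k$ distinct indices has $X_S=c'I$, where $c'\ge c-\varepsilon$, and $c'=1$ if $c=1$.

**No.** For every admissible $m$, the matrix $X=\sum_i m_iv_iv_i^\top$ satisfies

* (a) $\frac1d\operatorname{tr}(X+tI)^{-1}\ge s_c(t)-\varepsilon$ for all $t\ge\varepsilon$;
* (b) $\lambda_{\min}(X)\le(\sqrt c-1)^2+\varepsilon$;
* (c) $\det(X+t_*I)^{1/d}\le c/\rho_D(c)+\varepsilon$.

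### The idea

The key idea of [10] is that selecting data in the presence of prior information $C_0\succ0$ has both a $d\times d$ form and an $n\times n$ form. If $V$ has columns $v_i$, then
$$\det(C_0+X_S)=\det C_0\cdot\det\,(I+V^\top C_0^{-1}V)_{S,S}. \tag{2}$$
That paper analyzes algorithms through both forms and through the inverse of the $n\times n$ matrix.

We use (2) for part 3 of Theorem 1 and for one step of Theorem 3. For Theorem 4 we follow a similar pair of matrices, the two inverses
$$G=(tI+VV^\top)^{-1},\qquad Y=(I+V^\top V/t)^{-1}=I-V^\top GV.$$
On No instances, our construction forces one equation for $G$ in terms of $Y$, and another for $Y$ in terms of $G$. Together they give (1) as an inequality.

The construction is modelled on set-cover reductions [6, 11], with random orthonormal bases in place of partition systems. The equations are Schwinger–Dyson identities, a standard random-matrix tool [4]. We prove the version we need.

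We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms.

## 2. The reduction

### Label Cover

An instance is a simple bipartite graph $(L,R,E)$ with left degree $\Delta$ and right degree $h$, together with alphabets $\Sigma,\Gamma$ and maps $\pi_{uw}:\Sigma\to\Gamma$ for $uw\in E$. Labels $a_u\in\Sigma$ and $\ell_w\in\Gamma$ satisfy the edge $uw$ if $\pi_{uw}(a_u)=\ell_w$. The *value* is the largest fraction of edges satisfied by one labeling.

We use the following consequence of the PCP theorem and parallel repetition [1, 6, 17].

> For every $\delta>0$ there are constants $\Delta,h$ and fixed finite alphabets $\Sigma,\Gamma$, with $|\Sigma|\ge2$, for which it is NP-hard to distinguish value $1$ from value at most $\delta$.

Replacing each right vertex by a fixed number of copies preserves the value and multiplies $\Delta$ by that number. So we assume that $\Delta$ is even and $c\Delta$ is an integer. We identify each neighbourhood $N(u)$, $u\in L$, with $[\Delta]$, and each $N(w)$, $w\in R$, with $[h]$.

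### A flat frame

There is a rational $\Delta\times c\Delta$ matrix $F$ whose columns have norm at most $1$ and which satisfies
$$FF^\top=c'I,\qquad c-\varepsilon\le c'\le c,\qquad F_{wj}^2\le3/\Delta. \tag{3}$$

To construct it, take the $\Delta$ rows, indexed by $r\in[\Delta/2]$,
$$\sqrt{\tfrac2{c\Delta}}\Big(\cos\tfrac{\pi(2r-1)j}{c\Delta}\Big)_{j\in[c\Delta]},\qquad \sqrt{\tfrac2{c\Delta}}\Big(\sin\tfrac{\pi(2r-1)j}{c\Delta}\Big)_{j\in[c\Delta]}.$$
They are orthonormal, and every column has squared norm $1/c$. Complete them to an orthogonal matrix. Approximate it by a rational orthogonal matrix; these are dense, by the Cayley transform. Keep the first $\Delta$ rows and multiply them by a rational number slightly below $\sqrt c$. If $c=1$, omit the scaling, so that $c'=1$.

### The vectors

Let $p\ge1/\varepsilon$ be a large constant and put $D=hp$. Each $w\in R$ gets a *cell*, a copy of $\mathbb R^D$ with standard basis $\{e_{u,i}:u\in N(w),\ i\in[p]\}$. The ambient space is the direct sum of the cells, so
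$$d=D|R|=\Delta p|L|.$$
For each $w\in R$ and $\ell\in\Gamma$, Section 3 will choose a rational matrix $U_{w,\ell}\in SO(D)$. For every index $\nu=(u,a,j,i)\in L\times\Sigma\times[c\Delta]\times[p]$, define
$$v_\nu=\bigoplus_{w\in N(u)}F_{wj}\,U_{w,\pi_{uw}(a)}\,e_{u,i},$$
with zero in all other cells. Then $\|v_\nu\|\le1$, and there are $n=|\Sigma|k$ vectors, where $k=cd$.

### Completeness

By (3), for fixed $u,a,i$,
$$\sum_j v_{u,a,j,i}\,v_{u,a,j,i}^\top=c'\bigoplus_{w\in N(u)}U_{w,\pi_{uw}(a)}\,e_{u,i}e_{u,i}^\top\,U_{w,\pi_{uw}(a)}^\top. \tag{4}$$
Suppose a labeling satisfies every edge. Select the $k$ indices $(u,a_u,j,i)$. In cell $w$ only the matrix $U_{w,\ell_w}$ occurs. Summing (4) over $u$ and $i$ gives $X_S=c'I$.

## 3. Choosing the rotations

A *configuration with cap $M$* consists of a set $W\subseteq R$ and weights $m\in[0,M]^n$. Given a configuration, we use the following notation.

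* $V$ is the matrix whose column $\nu$ is $\sqrt{m_\nu}\,v_\nu$ restricted to the cells in $W$. We put $X=VV^\top$.
* $\Pi_w$ is the projection onto cell $w\in W$.
* $P_{w\ell}$ is the coordinate projection of $\mathbb R^n$ onto the indices $(u,a,j,i)$ with $u\in N(w)$ and $\pi_{uw}(a)=\ell$.
* $V_{w\ell}=\Pi_wVP_{w\ell}$ and $K_w=\sum_\ell V_{w\ell}^\top V_{w\ell}$. Note that $\sum_\ell V_{w\ell}=\Pi_wV$.
* $\tau(Z)=\operatorname{tr}(Z)/D$, for a square matrix $Z$ of any size.

Call an $n\times n$ matrix *block diagonal* if its entries vanish between indices with different pairs $(u,i)$. The blocks have size $|\Sigma|c\Delta$, which does not depend on $p$. Each $K_w$ is block diagonal, because the columns of $U_{w,\ell}$ are orthonormal. By (4),
$$\|K_w\|\le\|V\|^2\le Mch|\Sigma|. \tag{5}$$

Let $(y_\alpha)$ be an orthonormal eigenbasis of $X$, with eigenvalues $\lambda_\alpha$. For a block diagonal $B$ and a function $\kappa$ of two variables, put
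$$\Lambda_{w,B}(\kappa)=D^{-2}\sum_{\alpha,\beta}\kappa(\lambda_\alpha,\lambda_\beta)\,T_{\alpha\beta},$$
where
$$T_{\alpha\beta}=\|\Pi_wy_\alpha\|^2\,\big(y_\beta^\top VBK_wV^\top y_\beta\big)-\sum_\ell\big(y_\alpha^\top VV_{w\ell}^\top y_\alpha\big)\big(y_\beta^\top VBV_{w\ell}^\top y_\beta\big).$$
If $\kappa(x,y)=f_1(x)f_2(y)$, then
$$\Lambda_{w,B}(\kappa)=\tau(\Pi_wf_1(X))\,\tau(K_wV^\top f_2(X)VB)-\sum_\ell\tau(f_1(X)VV_{w\ell}^\top)\,\tau(f_2(X)VBV_{w\ell}^\top). \tag{6}$$

For a $C^1$ function $\varphi$, let $\varphi^{[1]}(x,y)=\frac{\varphi(x)-\varphi(y)}{x-y}$, with $\varphi^{[1]}(x,x)=\varphi'(x)$. Define
$$\Psi_{w,B}(\varphi)=\Lambda_{w,B}(\varphi^{[1]})+\tau(\Pi_w\varphi(X))\,\tau(K_wB)-\tau(\Pi_w\varphi(X)VBV^\top).$$

**Lemma 5.** Fix $\Delta,h,\Sigma,\Gamma,F$, numbers $M_0,\xi>0$, and finitely many $C^1$ functions $\varphi$ on $[0,\infty)$. For every sufficiently large constant $p$, rational matrices $U_{w,\ell}\in SO(D)$ can be assigned to any instance in deterministic polynomial time so that
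$$|\Psi_{w,B}(\varphi)|\le\xi\|B\|$$
for each listed $\varphi$, every configuration with cap $M_0$, every $w\in W$, and every block diagonal $B$.

*Proof.* Assume $\|B\|\le1$. Implicit constants depend on the fixed data, but not on $p$ or the instance.

*Reduction to polynomials.* By (5), the spectrum of $X$ lies in a fixed interval. For any matrix $Z$ we have $\sum_\alpha|y_\alpha^\top Zy_\alpha|\le\|Z\|_*$. The four quadratic forms in $T_{\alpha\beta}$ come from matrices of rank $O(p)$ and norm $O(1)$. Hence $\sum|T_{\alpha\beta}|=O(D^2)$, and $|\Psi_{w,B}(\varphi)|=O(\|\varphi\|_{C^1})$, with the norm taken on that interval. Polynomials are dense in $C^1$, so we may assume that the listed functions are polynomials of degree at most $r$.

*Locality.* Expand the traces in $\Psi_{w,B}(\varphi)$ using (6). Each factor $V$ or $V^\top$ moves along one edge of the graph, and $B$ stays at the same left vertex. So $\Psi_{w,B}(\varphi)$ depends only on the ball of radius $2r+2$ around $w$. We may therefore restrict all matrices to this ball, where they have size $O(p)$.

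The degrees are bounded, so a greedy colouring $\chi$ of $R$ with $O(1)$ colours gives distinct colours to all right vertices in each such ball. We set $U_{w,\ell}=U^{\chi(w),\ell}$, where $(U^{\chi,\ell})$ is one fixed family of $O(1)$ matrices.

The *type* of a ball consists of its rooted graph, its neighbourhood numberings, its maps $\pi$, its colours, and its intersection with $W$. There are $O(1)$ types. We show that a family of independent Haar-distributed matrices works for all types with positive probability.

*The mean.* Fix a type, $m$, $B$, a label $\ell$ and an exponent $q\le r$. Put $Z=X^qVBV_{w\ell}^\top$. Let $\Xi$ be an antisymmetric matrix supported on cell $w$. Replacing $U_{w,\ell}$ by $e^{\sigma\Xi}U_{w,\ell}$ preserves the joint distribution of the matrices in the ball. At $\sigma=0$, both $V$ and $V_{w\ell}$ have derivative $\Xi V_{w\ell}$. Hence the derivative
$$\dot Z=\sum_{q_1+q_2=q-1}X^{q_1}\big(\Xi V_{w\ell}V^\top-VV_{w\ell}^\top\Xi\big)X^{q_2}VBV_{w\ell}^\top+X^q\,\Xi\, V_{w\ell}BV_{w\ell}^\top-X^qVBV_{w\ell}^\top\Xi$$
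has expectation zero.

Take $\Xi=\Xi_{xy}=e_xe_y^\top-e_ye_x^\top$, read off the $(x,y)$ entry, and sum over all coordinates $x,y$ of cell $w$. For any matrices $Z_1,Z_2$,
$$\sum_{x,y}(Z_1\Xi_{xy}Z_2)_{xy}=\operatorname{tr}(\Pi_wZ_1)\operatorname{tr}(\Pi_wZ_2)-\sum_{x,y}(Z_1)_{xy}(Z_2)_{xy}.$$
The last sum has absolute value at most $D\|Z_1\|\|Z_2\|$. Divide by $D^2$ and sum over $\ell$. The divided difference of $x^q$ is $\sum_{q_1+q_2=q-1}x^{q_1}y^{q_2}$, so by (6) the products of traces add up to exactly $\Psi_{w,B}(x^q)$. By linearity,
$$\mathbb E\,\Psi_{w,B}(\varphi)=O(1/p).$$

*Concentration.* We use the following fact [12, Theorem 5.17]. Suppose a function of independent Haar matrices in $SO(D)$ is $L_0$-Lipschitz for the $\ell_2$-sum of the Frobenius metrics. Then it deviates from its mean by more than $\sigma$ with probability at most $2\exp(-\Omega(D\sigma^2/L_0^2))$.

The quantity $\Psi_{w,B}(\varphi)$ is a fixed polynomial in normalized traces. Each trace is of a product of $O(1)$ matrices of size $O(p)$ and norm $O(1)$. Since $|\tau(Z_1Z_2)|\le\|Z_1\|_F\|Z_2\|_F/D$, we may take $L_0=O(p^{-1/2})$. So for fixed $m$ and $B$,
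$$\Pr\big[\,|\Psi_{w,B}(\varphi)|>\xi/4\,\big]\le e^{-\Omega(p^2)}.$$

*Union bound.* Within a ball, the numbers $\sqrt{m_\nu}$ and the entries of the blocks of $B$ are $O(p)$ bounded real parameters. The blocks have constant size, so $\Psi_{w,B}(\varphi)$ is $O(1)$-Lipschitz in these parameters for the maximum norm. A net of size $e^{O(p)}$ therefore approximates all its values within $\xi/4$.

For large $p$, a union bound over types, polynomials and net points gives a family with $|\Psi_{w,B}(\varphi)|\le\xi/2$ throughout. A sufficiently close rational family satisfies the bound $\xi$. This finite family does not depend on the instance, so it can be built into the reduction. ∎

## 4. Soundness

Assume that the Label Cover instance has value at most $\delta$. Let $m^\circ$ be admissible, and put $X^\circ=\sum m^\circ_\nu v_\nu v_\nu^\top$.

### Test functions

We treat two cases together.

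* **Case A.** Here $z=-t<0$, $\theta=0$ and $g(x)=x$.
* **Case E.** Here $0<z<\theta$, and we assume $X^\circ\succeq\theta I$. Fix a $C^1$ function $g$ with $0\le g'\le1$, $g(0)>z$, and $g(x)=x$ for $x\ge\theta$.

In both cases $X^\circ\succeq\theta I$ and $x\le g(x)\le x+\theta$. Put $\varphi=1/(g-z)$. Both $\varphi(x)$ and $x\varphi(x)$ are bounded on $[0,\infty)$. Since $\varphi^{[1]}(x,y)=-g^{[1]}(x,y)\varphi(x)\varphi(y)$, we can write
$$\varphi^{[1]}(x,y)=-\varphi(x)\varphi(y)+\kappa(x,y),\qquad 0\le\kappa(x,y)\le\varphi(x)\varphi(y)\,(\mathbf 1_{x<\theta}+\mathbf 1_{y<\theta}). \tag{7}$$

### Pruning

Let $H>c$ and $\zeta>0$ be parameters. Choose an integer $M_0$ with $\sum_{M=1}^{M_0}1/M>c/\zeta$. We assume that the rotations satisfy Lemma 5 for $M_0$, $\xi$ and $\varphi$.

Let $N_M$ be the number of weights $m^\circ_\nu$ larger than $M$. Since $\sum_{M\ge1}N_M\le cd$, some positive integer $M\le M_0$ satisfies
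$$MN_M\le\zeta d. \tag{8}$$
Obtain $m$ from $m^\circ$ by setting these $N_M$ weights to zero.

The *load* of a cell is $1/D$ times the trace of its diagonal block in $\sum m_\nu v_\nu v_\nu^\top$. The average load is at most $c$. Let $W$ be the set of cells of load at most $H$. Then $|W|\ge(1-c/H)|R|$.

We use the notation of Section 3 for the configuration $(W,m)$, which has cap $M$. The matrix $X$ arises from $X^\circ$ by a perturbation of rank at most $N_M$, followed by passing to a principal submatrix. By interlacing, $X$ has at most $N_M$ eigenvalues below $\theta$.

Put
$$G=\varphi(X),\qquad Y=I-V^\top GV,\qquad s_w=\tau(\Pi_wG).$$

**Constants.** The letter $C$ denotes constants that depend only on $c,z,\theta,g,H$. Constants $C'$ may also depend on $\Delta,h,\Sigma,\Gamma$. Neither kind depends on $M$, $\zeta$, $p$ or the instance. We write $\eta$ for any quantity of the form
$$C(\sqrt\delta+\xi)+C'\zeta .$$

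We have $\|G\|,\|GV\|,\|V^\top GV\|\le C$. Jensen's inequality and $\tau(\Pi_wX)\le H$ give $s_w\ge1/(H+\theta-z)$. Thus $1/C\le s_w\le C$.

### The equation linking the two inverses

**Lemma 6.** For every block diagonal $B$,
$$\sum_{w\in W}\big|\,s_w\,\tau(K_wYB)-\tau(\Pi_wGVBV^\top)\,\big|\le\eta\,\|B\|\,|R|.$$

*Proof.* Assume $\|B\|\le1$, and put $\gamma_{w\ell}(B)=\tau(GVBV_{w\ell}^\top)$. By (6) and (7), the expression inside the absolute value equals
$$\Psi_{w,B}(\varphi)-\sum_\ell\gamma_{w\ell}(I)\gamma_{w\ell}(B)-\Lambda_{w,B}(\kappa).$$
By Lemma 5, the first term contributes at most $\xi|R|$ in total.

*The second term.* For fixed $w$, the projections $P_{w\ell}$ are mutually orthogonal. By Cauchy–Schwarz,
$$\sum_\ell|\gamma_{w\ell}(B)|\le\frac1D\sum_\ell\|\Pi_wGVBP_{w\ell}\|_F\,\|\Pi_wVP_{w\ell}\|_F\le\frac1D\|\Pi_wGVB\|_F\,\|\Pi_wV\|_F\le C.$$
Also $|\gamma_{w\ell}(I)|\le C\|V_{w\ell}\|_*/D$. Label each $w\in W$ by an $\ell_w$ that maximizes $\|V_{w\ell}\|_*$, and label the other right vertices arbitrarily.

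Put $x_{ua}=\frac1{\Delta p}\sum_{j,i}m_{u,a,j,i}$ and $x_u=\sum_ax_{ua}$. The average of $x_u$ over $L$ is at most $c$. Give $u$ the label $a$ with probability $x_{ua}/x_u$, or an arbitrary label if $x_u=0$. Let $q_{uw}$ be the probability that the edge $uw$ is satisfied. The average of $q_{uw}$ over $E$ is at most $\delta$.

The columns of $V_{w\ell_w}$ that belong to one vertex $u$ are multiples of the $p$ vectors $U_{w,\ell_w}e_{u,i}$. So they form a matrix of rank at most $p$. By (3), its squared Frobenius norm is at most $3p\,x_uq_{uw}$. Its nuclear norm is therefore at most $p\sqrt{3x_uq_{uw}}$. The triangle inequality and Cauchy–Schwarz now give
$$\sum_{w\in W}\frac{\|V_{w\ell_w}\|_*}{D}\le\frac1h\sum_{uw\in E}\sqrt{3x_uq_{uw}}\le|R|\sqrt{3c\delta}.$$
So the second term contributes at most $C\sqrt\delta\,|R|$.

*The third term.* Let $Q_w=\sum_\ell P_{w\ell}$. This projection commutes with $B$ and has rank at most $C'D$. Moreover $K_w=Q_wK_wQ_w$, $V_{w\ell}=\Pi_wV_{w\ell}Q_w$ and $\sum_wQ_w\preceq\Delta I$. Put
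$$a_{w\alpha}=\|\Pi_wy_\alpha\|^2+\varphi(\lambda_\alpha)\,\|Q_wV^\top y_\alpha\|^2 .$$
Then
$$\sum_wa_{w\alpha}\le1+\Delta\lambda_\alpha\varphi(\lambda_\alpha)\le C',\qquad\sum_\alpha a_{w\alpha}=D+\operatorname{tr}(Q_wV^\top GV)\le C'D.$$

The factors of $T_{\alpha\beta}$ satisfy the following bounds, the last of which also holds with $B=I$:
$$\varphi(\lambda_\alpha)\|\Pi_wy_\alpha\|^2\le Ca_{w\alpha},$$
$$\varphi(\lambda_\beta)\,|y_\beta^\top VBK_wV^\top y_\beta|\le\|K_w\|\,a_{w\beta},$$
$$\varphi(\lambda_\beta)\,|y_\beta^\top VBV_{w\ell}^\top y_\beta|\le\varphi(\lambda_\beta)\,\|V\|\,\|Q_wV^\top y_\beta\|\,\|\Pi_wy_\beta\|\le C\|V\|\,a_{w\beta}.$$
With (5), these give $\varphi(\lambda_\alpha)\varphi(\lambda_\beta)|T_{\alpha\beta}|\le C'M\,a_{w\alpha}a_{w\beta}$. By (7) and (8),
$$\sum_w|\Lambda_{w,B}(\kappa)|\le\frac{C'M}{D^2}\sum_{\alpha:\lambda_\alpha<\theta}\ \sum_wa_{w\alpha}\sum_\beta a_{w\beta}\le\frac{C'MN_M}{D}\le C'\zeta|R|.\qquad∎$$

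### The scalar inequality

**Lemma 7.** For $0<b\le C$,
$$\sum_{w\in W}(1+b\sqrt{s_w})^2\Big(\frac1{s_w}+z\Big)\le\big(c(1+b^2)+\eta\big)|R|.$$

*Proof.* Put
$$\omega_w=(1+b\sqrt{s_w})^2,\qquad K_\omega=\sum_w\omega_wK_w,\qquad K_s=\sum_ws_wK_w,\qquad A=I+K_s.$$

*Step 1: the equation for $G$.* We have
$$\tau(\Pi_wGX)=1+zs_w-\tau\big(\Pi_wG\,(g(X)-X)\big).$$
The last trace involves only eigenvalues below $\theta$. It is nonnegative, and its sum over $w$ is at most $CN_M/D\le C\zeta|R|$. Apply Lemma 6 with $B=I$, and multiply the term of cell $w$ by $\omega_w/s_w\le C$. This gives
$$\sum_w\omega_w(1/s_w+z)\le\tau(K_\omega Y)+\eta|R|. \tag{9}$$

*Step 2: the equation for $Y$.* We have $\sum_w\tau(\Pi_wGVBV^\top)=\tau((I-Y)B)$. So Lemma 6 gives, for every block diagonal $B$,
$$|\tau(AYB)-\tau(B)|\le\eta\|B\||R|.$$
Choose
$$B=2\int_0^\infty e^{-\sigma A}K_\omega e^{-\sigma A}\,d\sigma.$$
This matrix is symmetric and block diagonal, and $AB+BA=2K_\omega$. Since $0\preceq K_\omega\preceq CA$, we have $0\preceq B\preceq CI$.

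The matrices $A,Y,B$ are symmetric, so $\tau(AYB)=\frac12\tau(Y(AB+BA))=\tau(K_\omega Y)$. Multiplying $AB+BA=2K_\omega$ by $A^{-1}$ and taking traces gives $\tau(B)=\tau(A^{-1}K_\omega)$. Hence
$$\tau(K_\omega Y)\le\tau(A^{-1}K_\omega)+\eta|R|. \tag{10}$$

*Step 3: the budget.* All the matrices $K_w$ are supported on the at most $k$ coordinates where $m$ is nonzero. Take an orthonormal eigenbasis of $K_s$ in that coordinate subspace. For a basis vector $f$, put
$$\mu_w=f^\top K_wf\ge0,\qquad\mu=\sum_w\mu_w,\qquad q=\sum_ws_w\mu_w.$$
Then $Af=(1+q)f$. By Cauchy–Schwarz, applied twice,
$$f^\top K_\omega f=\sum_w\mu_w(1+b\sqrt{s_w})^2\le(\sqrt\mu+b\sqrt q)^2\le(\mu+b^2)(1+q).$$
So $f^\top A^{-1}K_\omega f\le\mu+b^2$. The sum of $\mu$ over the basis is $\sum_w\operatorname{tr}K_w=\|V\|_F^2\le k$. Therefore
$$\tau(A^{-1}K_\omega)\le\frac{k(1+b^2)}D=c(1+b^2)|R|.$$
Combine this with (9) and (10). ∎

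### Proof of Theorem 4

Completeness was proved in Section 2.

**Parameters.** The function $s_c(t)$ is continuous in $(c,t)$, and it decreases to $0$ as $t\to\infty$. Choose a grid $\varepsilon=t_0<\dots<t_N$ with
$$s_c(t_{i-1})-s_c(t_i)\le\varepsilon/2,\qquad s_c(t_N)\le\varepsilon.$$
By monotonicity, it suffices to prove (a) at the grid points with error $\varepsilon/2$.

We use Case A for each grid point. We use Case E with $\theta=(\sqrt c-1)^2+\varepsilon$ and $z=z_E=\theta-\varepsilon/2$. The remaining constants are chosen in this order.

1. Choose $c_1$ with $c<c_1<(1+\sqrt{z_E})^2$, and then $H$ with $c/(1-c/H)<c_1$. Take $c_1$ close enough to $c$, and $H$ large enough, that $(1-c/H)\,s_{c_1}(t_i)\ge s_c(t_i)-\varepsilon/4$ for all $i$. This fixes the constants $C$. Put $\eta_0=c_1(1-c/H)-c>0$.
2. Choose $\delta$ and $\xi$ so that $C(\sqrt\delta+\xi)\le\eta_0/2$ in Lemma 7. This fixes the Label Cover parameters, $F$ and the constants $C'$.
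3. Choose $\zeta\le\varepsilon^2/4$ with $C'\zeta\le\eta_0/2$. This fixes $M_0$.
4. Apply Lemma 5 to the finitely many test functions to obtain $p$ and the rotations.

With these choices, Lemma 7 gives
$$\frac1{|W|}\sum_{w\in W}\Theta(s_w)\le c_1(1+b^2),\qquad\text{where }\ \Theta(s)=(1+b\sqrt s)^2(1/s+z). \tag{11}$$

**Proof of (a).** Let $z=-t$ for a grid point $t$. The function
$$\Theta(s)=s^{-1}+2bs^{-1/2}+b^2-t-2tb\sqrt s-tb^2s$$
is convex. Let $\bar s$ be the average of $s_w$ over $W$, and take $b=\sqrt{\bar s}$. Jensen's inequality and (11) give $(1+\bar s)(1/\bar s-t)\le c_1$. Equivalently,
$$t\bar s+\frac{c_1\bar s}{1+\bar s}\ge1 .$$
By (1), $\bar s\ge s_{c_1}(t)$. Interlacing now gives
$$\frac1d\operatorname{tr}(X^\circ+tI)^{-1}\ge\frac1d\operatorname{tr}(X+tI)^{-1}-\frac{N_M}{dt}\ge\Big(1-\frac cH\Big)s_{c_1}(t)-\frac\zeta t\ge s_c(t)-\frac\varepsilon2 .$$

**Proof of (b).** Suppose $X^\circ\succeq\theta I$, so that Case E applies with $z=z_E$. Take $b=z^{-1/4}$, and write any $s>0$ as $b^2\sigma^2$ with $\sigma>0$. Hölder's inequality gives
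$$\Theta(s)=b^{-4}(1+b^2\sigma)^2(1+b^2\sigma^{-2})\ge b^{-4}(1+b^2)^3=(1+\sqrt z)^2(1+b^2).$$
Then (11) gives $(1+\sqrt{z_E})^2\le c_1$, contrary to the choice of $c_1$.

**Proof of (c).** With $s=s_c(t)$, put
$$\Phi(t)=-\log s+c\log(1+s)-\frac{cs}{1+s}.$$
Differentiating, and using $t=1/s-c/(1+s)$, gives $\Phi'(t)=s_c(t)$. As $t\to\infty$, we have $\Phi(t)-\log t\to0$. As $t\to0$, $s$ tends to $1/(c-1)$, or to $\infty$ if $c=1$. In both cases
$$\Phi(t)\to c\log c-(c-1)\log(c-1)-1=\log\big(c/\rho_D(c)\big).$$

Let $0<t_*<T$, and run the reduction with a parameter $\varepsilon'\le\min\{\varepsilon,t_*\}$ in place of $\varepsilon$. Since $\operatorname{tr}X^\circ\le cd$, the AM–GM inequality and (a) give
$$\begin{aligned}\tfrac1d\log\det(X^\circ+t_*I)&=\tfrac1d\log\det(X^\circ+TI)-\int_{t_*}^T\tfrac1d\operatorname{tr}(X^\circ+tI)^{-1}\,dt\\&\le\Phi(t_*)+\big[\log(T+c)-\Phi(T)\big]+\varepsilon'T .\end{aligned}$$
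Choose a small rational $t_*$ and a large $T$, and then a small $\varepsilon'$. This proves (c). Decreasing $\varepsilon$ to $\varepsilon'$ only strengthens the other assertions. ∎

## 5. Proofs of Theorems 1 and 2

**Theorem 2.** Apply Theorem 4 and let $\varepsilon\to0$. The optimal values are bounded as follows.

| Objective | Yes (distinct indices) | No (repetitions allowed) |
|---|---|---|
| $(\det X_S)^{1/d}$ | at least $c-\varepsilon$ | at most $c/\rho_D(c)+\varepsilon$ |
| $\frac1d\operatorname{tr}X_S^{-1}$ | at most $1/(c-\varepsilon)$ | at least $s_c(\varepsilon)-\varepsilon$ |
| $\lambda_{\min}(X_S)$ | at least $c-\varepsilon$ | at most $(\sqrt c-1)^2+\varepsilon$ |

We have $s_c(\varepsilon)\to1/(c-1)$, read as $\infty$ when $c=1$. So the three gaps tend to $\rho_D(c)$, $\rho_A(c)$ and $\rho_E(c)$. ∎

**Theorem 1.** Apply Theorem 4 with $c=1$ and a small parameter $\varepsilon'$.

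1. In the Yes case the vectors contain an orthonormal basis. In the No case, $\det X_S\le(1/e+\varepsilon')^d$ for every $S$ of size $d$.
2. Use the points $0,v_1,\dots,v_n$. Some largest simplex has its vertices among these points. In the Yes case its volume is at least $1/d!$. In the No case, expand the $(d+1)\times(d+1)$ volume determinant along its row of ones. This bounds the volume by $(d+1)(1/e+\varepsilon')^{d/2}/d!$. The factor $d+1$ is negligible because $d\ge1/\varepsilon'$.
3. Let $V$ have columns $v_i$. Take $J=I+V^\top V/t_*$ and $s=d\le n/2$. By (2), $\det J_{S,S}=t_*^{-d}\det(t_*I+X_S)$. By (c), the Yes and No values differ by at least $-d\log(1/e+\varepsilon')$. For $s=n-d$, use $J^{-1}$ and the complementation identity $\det J_{S,S}=\det J\cdot\det(J^{-1})_{S^c,S^c}$, as in [10]. ∎

The Yes solution takes exactly one index from each part $\{(u,a,j,i):a\in\Sigma\}$. So the base $e$ in the Nikolov–Singh estimation algorithm for partition constraints [14] is also optimal.

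## 6. The algorithm: proof of Theorem 3

Assume $C_0+\sum_iv_iv_i^\top\succ0$, since otherwise every set has value zero. Let $\mathrm{OPT}$ denote the maximum in Theorem 3. For $x\in[0,1]^n$ with $\sum x_i=k$, put
$$X(x)=C_0+\sum_ix_iv_iv_i^\top,\qquad \ell_i(x)=v_i^\top X(x)^{-1}v_i .$$

**Step 1: a fractional solution.** We find a rational feasible $x$ such that
$$\det X(x)\ge\mathrm{OPT}/e,\qquad\text{and}\qquad \ell_i(x)\le\bar\ell:=\frac{d+1/2}k\ \text{ whenever }x_i<1. \tag{12}$$

Let $x^*$ maximize the concave function $\log\det X(x)$. If $x_i^*<1$, optimality gives $\ell_i(x^*)\le\ell_j(x^*)$ for every $j$ with $x_j^*>0$. Hence
$$k\,\ell_i(x^*)\le\sum_jx_j^*\ell_j(x^*)\le d.$$

The ellipsoid method finds a feasible $x$ within additive error $\gamma$ of the optimum. Let $\mu_1,\dots,\mu_d$ be the eigenvalues of $X(x^*)^{-1}X(x)$. Optimality of $x^*$ gives $\sum(\mu_j-1)\le0$, and therefore $\sum(\mu_j-1-\log\mu_j)\le\gamma$. It follows that $\mu_j=1+O(\sqrt\gamma)$ for all $j$, and so $\ell_i(x)=(1+O(\sqrt\gamma))\,\ell_i(x^*)$.

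Take $\gamma$ to be a sufficiently small constant times $d^{-2}$. Then every $i$ with $\ell_i(x)>(d+1/4)/k$ has $x_i^*=1$. Fix these coordinates to $1$ and solve again with error $\gamma$. The point $x^*$ is still feasible, so the same estimate applies to the new solution, which therefore satisfies (12).

From now on $x$ is this solution, and $\ell_i=\ell_i(x)$.

**Step 2: a real-rooted polynomial.** Define
$$P(t)=\sum_{S\subseteq[n]}\det(C_0+X_S)\prod_{i\in S}tx_i\prod_{i\notin S}(1-x_i)=\sum_ja_jt^j .$$
Suppose first that $C_0\succ0$. Put $J=I+V^\top C_0^{-1}V$, where $V$ has columns $v_i$. By (2),
$$P(t)=\det C_0\cdot\det\Big(\operatorname{diag}(1-x)+t\,\operatorname{diag}(x)^{1/2}J\operatorname{diag}(x)^{1/2}\Big).$$
The two matrices in this pencil are positive semidefinite and their sum is positive definite. So $P$ has only real roots. For singular $C_0$ the same follows by taking a limit, since $P(1)=\det X(x)>0$.

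**Step 3: a lower bound on $P$.** Let $t>0$ and $b_i=1-x_i+tx_i$. The determinant is affine in the weight of each rank-one term, so
$$P(t)=\prod_ib_i\cdot\det\Big(C_0+\sum_i\frac t{b_i}\,x_iv_iv_i^\top\Big).$$
The function $y\mapsto\log\det(C_0+\sum e^{y_i}x_iv_iv_i^\top)$ is convex, because by Cauchy–Binet it is the logarithm of a nonnegative combination of exponentials. Its gradient at $0$ is $(x_i\ell_i)_i$. Using the tangent plane at $0$ and $k=\sum x_i$, we get
$$\log\frac{P(t)}{t^k\det X(x)}\ge\sum_i\big[(1-x_i\ell_i)\log b_i-x_i(1-\ell_i)\log t\big].$$

Terms with $x_i\in\{0,1\}$ vanish. For the others, $\ell_i\le\bar\ell<1$. The weighted AM–GM inequality gives
$$b_i\ge(1-x_i\ell_i)\Big(\frac t{1-\ell_i}\Big)^{x_i(1-\ell_i)/(1-x_i\ell_i)}.$$
So the $i$-th term is at least
$$(1-x_i\ell_i)\log(1-x_i\ell_i)-x_i(1-\ell_i)\log(1-\ell_i)\ \ge\ -x_i\,\psi(\ell_i),$$
where $\psi(\ell)=\ell+(1-\ell)\log(1-\ell)$.

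On $[0,\bar\ell]$ we have $0\le\psi'\le\log(2k)$. Also $k\,\psi(d/k)=d\log\rho_D(k/d)$. Therefore
$$\inf_{t>0}\frac{P(t)}{t^k}\ge e^{-k\psi(\bar\ell)}\det X(x)\ge\frac{\rho_D(k/d)^{-d}}{\sqrt{2k}}\det X(x). \tag{13}$$

**Step 4: extracting a coefficient.** This is a standard univariate capacity bound, in the style of Gurvits. By Newton's inequalities, the sequence $j!\,a_j$ is log-concave and has no internal zeros. The infimum in (13) is positive, so $k$ lies between the lowest and highest degrees of $P$, and $a_k>0$.

Hence there is $r>0$ with $j!\,a_j\le k!\,a_k\,r^{j-k}$ for all $j$. This gives $P(t)\le k!\,a_kr^{-k}e^{rt}$. Taking $t=k/r$, and using (12), (13) and $k!\le e\sqrt k\,(k/e)^k$,
$$a_k\ge\frac{k^ke^{-k}}{k!}\inf_{t>0}\frac{P(t)}{t^k}\ge\frac{\rho_D(k/d)^{-d}}{\sqrt2\,e^2k}\,\mathrm{OPT}\ge\frac{\rho_D(k/d)^{-d}}{11k}\,\mathrm{OPT}.$$

**Step 5: rounding.** Include each $i$ in $S$ independently with probability $x_i$, and condition on $|S|=k$. The expectation of $\det(C_0+X_S)$ is then $a_k/\Pr[|S|=k]\ge a_k$.

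This ratio is the coefficient of $t^k$ in $P$ divided by the coefficient of $t^k$ in $\prod_ib_i$. Both can be computed exactly by interpolation. Conditioning further on $i\in S$ or $i\notin S$ amounts to replacing $x_i$ by $1$ or $0$. So the method of conditional expectations finds a set of size $k$ and value at least $a_k$ in polynomial time. ∎
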